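# The Jacquet–Langlands correspondence from local geometry: all inner forms of GL(n), and stable packets for reductive groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Mieda gave a purely local proof of the Jacquet–Langlands correspondence for $\mathrm{GL}_n$ when $n$ is prime and the division algebra has invariant $1/n$. We remove both restrictions and treat all inner forms. We also prove a Jacquet–Langlands correspondence between stable packets for arbitrary reductive $p$-adic groups. It applies to every discrete series whose Fargues–Scholze parameter is elliptic or has abelian centralizer.

## 1. Introduction

Let $F/\mathbb Q_p$ be finite, with uniformizer $\varpi$, residue cardinality $q$ and absolute Galois group $\Gamma$. Fix $\ell\ne p$ and an isomorphism $\overline{\mathbb Q}_\ell\cong\mathbb C$. Discrete series are irreducible and have unitary central character. The non-unitary case follows by twisting.

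### 1.1. Known results

Rogawski [R2] and Deligne–Kazhdan–Vignéras [DKV] proved the Jacquet–Langlands correspondence for $\mathrm{GL}_n$ with the global trace formula. For the division algebra of invariant $1/n$, Mieda [Mi] constructed it on rational Grothendieck groups, as $\pm1/n$ times the cohomology of the Drinfeld tower. He proved locally that this map preserves irreducibility when $n$ is prime. I know of no local proof for general $n$.

Hansen–Kaletha–Weinstein [HKW] extended the underlying Lefschetz formula to all reductive groups. Their theorem on packets assumes the refined local Langlands correspondence.

For an elliptic Fargues–Scholze parameter, Fu [Fu] showed that every representation with that parameter occurs in some stable virtual character. Kazhdan–Varshavsky [KV] obtained an endoscopic decomposition. These two results concern only supercuspidal representations, and they do not assert positivity of the coefficients or minimality.

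Stable packets and their transfer are also known for particular families, by global or explicit methods; see for instance [Ar], [FKS], [Ma].

### 1.2. Results

Let $G$ be a connected reductive group over $F$. Identify the basic classes $b\in B(G)$ with the characters of $Z(\hat G)^\Gamma$, written additively. Each gives an inner form $G_b$. Put $\epsilon_b=(-1)^a$, where $a$ is the split rank of the derived group of $G_b$.

Throughout, $\Theta_\pi$ is the character of $\pi$ **restricted to the strongly regular elliptic set**. A function $v$ on this set is *stable* if it is constant on stable conjugacy classes. Its *transfer* from $G_b$ to $G_{b'}$ is then
$$(\operatorname{tr}v)(\gamma')=\epsilon_b\epsilon_{b'}\,v(\gamma),\qquad \gamma\text{ stably conjugate to }\gamma'.$$
For a discrete series $\pi$, let $d(\pi)>0$ be its formal degree divided by that of the Steinberg representation.

Let $\varphi_\pi$ be the semisimple parameter of [FS], and let $S_\varphi\subset\hat G$ be the centralizer of $\varphi$. A representation of $\hat G$ or $S_\varphi$ has *degree* $\theta$ if $Z(\hat G)^\Gamma$ acts on it by $\theta$.

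**Theorem A.** *Let $n\ge1$ be arbitrary, and let $\mathrm{GL}_m(D)$ be any inner form of $\mathrm{GL}_n(F)$. The following has a purely local proof. There is a unique bijection $\pi\mapsto\pi'$ between the discrete series of the two groups such that*
$$(-1)^n\Theta_\pi(g)=(-1)^m\Theta_{\pi'}(g')$$
*for all regular elliptic $g,g'$ with the same characteristic polynomial. In particular, Mieda's map preserves irreducibility for every $n$.*

**Theorem B.** *Let $G$ and $p$ be arbitrary. Let $\pi$ be a discrete series of some $G_{b_0}(F)$, with $b_0$ basic, and put $\varphi=\varphi_\pi$. Assume that*

*(a) $S_\varphi$ is abelian, or (b) $S_\varphi/Z(\hat G)^\Gamma$ is finite.*

*Then for each basic $b$ there is a finite nonempty set $\Pi_b$ of discrete series of $G_b(F)$ with parameter $\varphi$, such that $\pi\in\Pi_{b_0}$ and the following hold.*

1. *The function $\Theta_b=\sum_{\sigma\in\Pi_b}d(\sigma)\Theta_\sigma$ is stable, and its transfer to $G_{b'}$ is $\Theta_{b'}$.*
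2. *In any stable linear combination of discrete series characters of $G_b(F)$, the part supported on $\Pi_b$ is a multiple of $\Theta_b$.*
3. *The sum $\sum_{\sigma\in\Pi_b}d(\sigma)^2$ is independent of $b$. In case (a), all $d(\sigma)$ equal $d(\pi)$, so $|\Pi_b|$ is independent of $b$.*

By (1) and (2), the packets are determined by characters alone, and two packets are equal or disjoint. So the discrete series satisfying (a) or (b) are partitioned into minimal stable packets, and transfer is a bijection between the packets of $G_b$ and those of $G_{b'}$.

Case (a) includes non-supercuspidal representations. For example, let $G$ be split, possibly exceptional. Let $\pi$ be any discrete series constituent of a principal series whose inducing character has trivial Weyl stabilizer. Then $S_\varphi=\hat T$.

The third theorem needs no hypothesis on the parameter.

**Theorem C.** *Let $v$ be a stable $\mathbb Z$-linear combination of characters of irreducible representations of $G_b(F)$ with unitary central character and parameter $\varphi$. Let $W$ be a representation of $S_\varphi$ of degree $b'-b$. Then $\dim W\cdot\operatorname{tr}v$ is a $\mathbb Z$-linear combination of characters of irreducible representations of $G_{b'}(F)$ with parameter $\varphi$.*

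When $W$ is a representation of $\hat G$, this follows from [HKW]. The standard representation of $\mathrm{GL}_n$ gives Mieda's denominator $n$.

**What is new.** The bijection in Theorem A is classical; as in [Mi], the contribution is the local proof. It uses no automorphic forms, no Shimura varieties and no nonabelian case of the classical local Langlands correspondence. Theorems B and C are, to my knowledge, new as statements.

All character identities here are on the elliptic set. For $D^\times$ this contains every regular element. For other groups I make no claim at non-elliptic elements, and I do not prove Theorem B without (a) or (b).

**Method and credits.** We show that $\operatorname{Rep}(S_\varphi)$ acts on the integral lattice of elliptic characters, with duals acting as adjoints. A character of $S_\varphi$ therefore preserves vectors of norm one, which gives irreducibility. For $\mathrm{GL}_n$, an iterated Fourier transform shows that $S_\varphi$ is a torus.

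For elliptic $\varphi$, the categorical action is in [FS, §X.2]. Detecting stability by Hecke eigenvalues comes from [Fu] and [KV]. Comparing formal degrees through germs goes back to Shahidi [Sh]. The Fourier construction adapts that of Drinfeld and Laumon [La], using the transform of Anschütz–Le Bras [AL].

## 2. Results used

Let $Z_0$ be the group of elements $\lambda(\varpi)$, where $\lambda$ is a cocharacter of the split centre of $G$. It is discrete and cocompact in the centre. Fix a basis $z_1,\dots,z_r$ of $Z_0$ and a unitary character $\omega$ of $Z_0$. Write $\operatorname{Ext}_\omega$ for extensions among smooth representations on which $Z_0$ acts by $\omega$.

For basic $b$, let $E_b$ be the group of functions generated by the $\Theta_\sigma$, for $\sigma$ an irreducible representation of $G_b(F)$ of this kind. Put $E=\bigoplus_bE_b$.

### Harmonic analysis

**(H1)** The elliptic inner product satisfies
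$$\langle\Theta_\sigma,\Theta_\tau\rangle=\sum_i(-1)^i\dim\operatorname{Ext}^i_\omega(\sigma,\tau)$$
([SS, §III.4], [Be]). It is therefore a positive definite $\mathbb Z$-valued symmetric form on $E$, with the $E_b$ taken mutually orthogonal. Discrete series characters are orthonormal [Me]. For $\mathrm{GL}_n(F)$ they form a basis [Ze].

**(H2)** Extend $d$ to $E$ by $d(v)=\sum_\pi\langle v,\Theta_\pi\rangle d(\pi)$, a finite sum over discrete series. Let $v\in E_b$, and let $X$ be regular in the Lie algebra of an elliptic maximal torus. For $j\gg0$, the value $v(\exp\varpi^{2j}X)$ is a polynomial in $q^j$ with constant term $\epsilon_b\,d(v)$.

This is the Shalika germ expansion of the Euler–Poincaré function $f$ of $v$ [SS, §III.4]. The germ at the identity is computed in [R1], and $f(1)$ is given by the Plancherel formula.

These are local results. Some proofs use Kazhdan's density theorem, which has a local proof through the local trace formula [MW].

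### Geometry

**(G1)** [FS, Ch. VII; HHS, §1.3] The category $\mathcal D=D_{\rm lis}(\mathrm{Bun}_G,\overline{\mathbb Q}_\ell)$ is glued from the derived categories of smooth representations of the groups $G_b(F)$, $b\in B(G)$. The gluing functors are $i_{b!}$, $i_b^*$ and $i_b^!$. Basic strata are open. For non-basic $b$, the split centre of $G_b$ has rank greater than $r$.

Call an object *finite* if it is compact and universally locally acyclic. The finite objects form the triangulated category generated by the $i_{b!}\sigma$ with $\sigma$ irreducible. If $B$ is finite, then $i_b^!B$ is admissible: its invariants under each open pro-$p$ subgroup form a perfect complex.

**(G2)** [FS, Ch. IX and Cor. X.1.3] Quasi-coherent complexes on the stack of $L$-parameters act on $\mathcal D$. The vector bundle attached to $V\in\operatorname{Rep}\hat G$ acts by the Hecke operator $T_V$, compatibly with Weil group actions when $V$ extends to the $L$-group. Global functions act on $i_{b!}\sigma$ through a semisimple parameter, which is $\varphi_\sigma$ when $b$ is basic. Parameters are compatible with twisting and parabolic induction.

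The $T_V$ preserve finite objects. We choose signs so that $V$ of degree $\theta$ moves the component of $b$ to that of $b+\theta$.

**(G3)** Each $z\in Z_0$ is an automorphism of every $G$-bundle. It therefore acts naturally on every object of $\mathcal D$, by the central action on each stratum. This commutes with $T_V$, because $z$ acts trivially on Satake sheaves. Put $x_i=\omega(z_i)^{-1}z_i-1$.

**(G4)** [HKW, Thm. 6.5.2 and Def. 3.2.7] Let $b,b'$ be basic, let $V$ have degree $b'-b$, and let $T\subset G_{b'}$ be an elliptic maximal torus. At a strongly regular $t\in T(F)$, the virtual character of $i_{b'}^*T_Vi_{b!}\sigma$ is
$$\epsilon_b\epsilon_{b'}\sum_\iota m_V(\iota)\,\Theta_\sigma(\iota t).\tag{1}$$
Here $\iota$ runs over the finitely many $G_b(F)$-classes of admissible embeddings $T\to G_b$. Thus the $\iota t$ represent the conjugacy classes stably conjugate to $t$.

The $\iota$ are indexed by a fibre of $X_*(T)_\Gamma\to\pi_1(G)_\Gamma$, and $m_V(\iota)$ is the total multiplicity of the weights of $V$ lying over $\iota$. Hence $m_V(\iota)\ge0$ and $\sum_\iota m_V(\iota)=\dim V$. Each $m_V(\iota)$ is positive for some $V$.

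The reference uses $i_{b*}$ and $b'=0$. The form above follows by Verdier duality and by replacing $G$ with $G_{b'}$.

## 3. The centralizer acts on the elliptic lattice

Fix a semisimple parameter $\varphi$ and put $S=S_\varphi$. Let $[Z/\hat G]$ be the component of the stack of parameters containing $\varphi$. The scheme $Z$ is affine of finite type. Put $R=\mathcal O(Z)^{\hat G}$, and let $\mathfrak m\subset R$ be the maximal ideal of $\varphi$.

Let $\mathcal D_\varphi\subset\mathcal D$ consist of the $\mathfrak m$-torsion objects, that is, those on which the local cohomology complex $R\Gamma_{\mathfrak m}\mathcal O$ acts as the identity. It is closed under colimits and contains every $i_{b!}\sigma$ with parameter $\varphi$.

The orbit of $\varphi$ is closed, so $S$ is reductive. Luna's slice theorem [Lu] gives an $S$-stable affine $\Sigma\subset Z$ and an étale $R$-algebra $R'$ with
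$$[\Sigma/S]=[Z/\hat G]\times_{\operatorname{Spec}R}\operatorname{Spec}R'.$$
After shrinking, $R'/\mathfrak mR'=R/\mathfrak m$. Pullback is then a monoidal equivalence on $\mathfrak m$-torsion quasi-coherent complexes.

So $W\mapsto W\otimes R\Gamma_{\mathfrak m}\mathcal O_{[\Sigma/S]}$ defines a monoidal action $W\mapsto T_W$ of $\operatorname{Rep}S$ on $\mathcal D_\varphi$. It extends the Hecke action, and $T_{W^*}$ is adjoint to $T_W$. Every $W$ is a summand of some $V|_S$, so $T_W$ is a summand of $T_V$. Consequently $T_W$ preserves finite objects, commutes with the $x_i$, and moves components according to its degree.

Let $\mathcal D^f$ be the category of finite objects on which all $x_i$ are nilpotent. It is the direct sum of the categories $\mathcal D_\varphi^f=\mathcal D^f\cap\mathcal D_\varphi$. For $A\in\mathcal D^f$, let $[A]\in E$ be the family of elliptic virtual characters of its basic stalks. Let $E_\varphi$ be the image of $\mathcal D^f_\varphi$. By (H1), $E$ is the orthogonal sum of the $E_\varphi$.

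We want to express $\langle[A],[B]\rangle$ as an Euler characteristic in $\mathcal D$. The ordinary Euler form vanishes when $r>0$, so we modify it. A *coresolution* of $B$ is a sequence $B_0=B,B_1,\dots,B_r$ in $\mathcal D$ with distinguished triangles
$$B_{i-1}\to B_i\xrightarrow{x_i}B_i.$$

**Lemma 3.1.** *Let $A,B\in\mathcal D^f$.*

1. *For any coresolution of $B$, the space $\operatorname{Hom}^*(A,B_r)$ is finite-dimensional, with Euler characteristic $\langle[A],[B]\rangle$.*
2. *If $B=i_{b!}\sigma\in\mathcal D^f_\varphi$ with $\sigma$ irreducible, then $B$ has a coresolution in $\mathcal D_\varphi$.*

*Proof.* Let $L$ be the dual of the lattice of $F$-rational characters of $G$. For every $b$, valuations of these characters give a homomorphism $h:G_b(F)\to L$. It maps $Z_0$ isomorphically onto a subgroup of finite index.

Let $Q$ be the localization of $\mathbb C[L]$ at the augmentation ideal. The elements $y_i=h(z_i)-1$ are a regular system of parameters of $Q$. For a $Q$-module $M$, let $G_b(F)$ act on $\sigma\otimes M$ diagonally through $h$. Then $x_i$ acts as $y_i$.

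For (2), let $I$ be the injective hull of the residue field of $Q$. Let $I_i\subset I$ be the submodule killed by $y_{i+1},\dots,y_r$. The sequences
$$0\to I_{i-1}\to I_i\xrightarrow{y_i}I_i\to0$$
are exact. So $B_i=i_{b!}(\sigma\otimes I_i)$ is a coresolution. Each $B_i$ is a colimit of iterated extensions of $B$, and so lies in $\mathcal D_\varphi$.

For (1), additivity lets us assume $A=i_{b!}\sigma$ with $\sigma$ irreducible. Put
$$P_i=i_{b!}\big(\sigma\otimes Q/(y_1,\dots,y_i)\big).$$
Then $P_r=A$, and $P_i$ is the cone of $x_i$ on $P_{i-1}$.

By naturality, the two actions of $x_i$ on $\operatorname{Hom}^*(P_{i-1},B_i)$ agree. Both $\operatorname{Hom}^*(P_i,B_i)$ and $\operatorname{Hom}^*(P_{i-1},B_{i-1})$ are extensions of the kernel of this operator by its shifted cokernel. Therefore, as graded vector spaces,
$$\operatorname{Hom}^*(A,B_r)\cong\operatorname{Hom}^*(P_0,B)=\operatorname{Hom}^*_{G_b(F)}(\sigma\otimes Q,\ i_b^!B).$$

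Only the component of $i_b^!B$ in the Bernstein block of $\sigma$ contributes. By admissibility its total cohomology has finite length. Let $\tau$ be an irreducible constituent; $Z_0$ acts on it by $\omega$. Since $(\sigma\otimes Q)\otimes^{\mathbf L}_{\mathbb C[Z_0]}\omega=\sigma$, we have
$$\operatorname{Ext}^*_{G_b(F)}(\sigma\otimes Q,\tau)=\operatorname{Ext}^*_\omega(\sigma,\tau).$$
This proves finiteness. If $b$ is basic, then $i_b^!=i_b^*$, and (H1) gives the formula.

If $b$ is not basic, then $[A]=0$, and we must show that the Euler characteristic vanishes. There is a smooth surjection $G_b(F)/Z_0\to\mathbb Z$ that is nontrivial on the centre. It gives an exact sequence of finitely generated representations
$$0\to\sigma[t^{\pm1}]\xrightarrow{t-1}\sigma[t^{\pm1}]\to\sigma\to0.$$
As $\operatorname{Ext}^*_\omega(\sigma[t^{\pm1}],\tau)$ is finite-dimensional, $\operatorname{Ext}^*_\omega(\sigma,\tau)$ has Euler characteristic zero. ∎

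**Proposition 3.2.** *The rule $T_W[A]=[T_WA]$ defines an action of the representation ring of $S$ on $E_\varphi$, and*
$$\langle T_Wv,v'\rangle=\langle v,T_{W^*}v'\rangle.$$

*Proof.* Let $A,B\in\mathcal D^f_\varphi$, with $B=i_{b!}\sigma$ and $\sigma$ irreducible. Choose a coresolution $B_\bullet$ in $\mathcal D_\varphi$. Then $T_{W^*}B_\bullet$ is a coresolution of $T_{W^*}B$, and
$$\operatorname{Hom}^*(T_WA,B_r)=\operatorname{Hom}^*(A,T_{W^*}B_r).$$
Lemma 3.1 gives $\langle[T_WA],[B]\rangle=\langle[A],[T_{W^*}B]\rangle$. By additivity this holds for all $B\in\mathcal D^f_\varphi$.

If $[A]=0$, it follows that $[T_WA]\in E_\varphi$ is orthogonal to $E_\varphi$, hence zero. So the action is well defined. ∎

In particular the $T_V$ act on all of $E$, by formula (1), and $T_{V^*}$ is adjoint to $T_V$.

## 4. Transfer, and the proof of Theorem C

Extend the form to a Hermitian form on $E\otimes\mathbb C$. Call $V$ *large for $b$* if it is self-dual, has degree $0$, and all coefficients $m_V(\iota)$ for $b'=b$ are positive. Such $V$ exist, because there are finitely many conjugacy classes of maximal tori.

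**Lemma 4.1.** *Let $v\in E_b\otimes\mathbb C$, and let $V\in\operatorname{Rep}\hat G$ have degree $b'-b$.*

1. *For fixed $v$ and $b'$, the $T_Vv$ span a finite-dimensional space.*
2. *$d(T_Vv)=\dim V\cdot d(v)$.*
3. *If $v$ is stable, then $T_Vv=\dim V\cdot\operatorname{tr}v$.*
4. *Suppose $V$ is large for $b$. The eigenvalues of $T_V$ on $E_b\otimes\mathbb C$ have absolute value at most $\dim V$. The sequence $(T_V/\dim V)^jv$ converges to a stable element $v^{\rm st}$. Moreover, $v$ is stable if and only if $T_Vv=\dim V\cdot v$.*

*Proof.* Use formula (1). On each of the finitely many elliptic tori, $T_Vv$ is a combination of the finitely many functions $v\circ\iota$. This gives (1). Taking constant terms as in (H2) gives (2). Part (3) is immediate.

For (4), consider the functions on the conjugacy classes within one stable class. On these, $T_V/\dim V$ is a stochastic matrix with positive entries. Its powers converge to a projection onto the constants. By (1), the limit lies in $\mathbb C[T_V]v$. ∎

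**Proposition 4.2.** *Let $v\in(E_b\cap E_\varphi)\otimes\mathbb C$, and let $W\in\operatorname{Rep}S$ have degree $b'-b$.*

1. *If $v$ is stable, then $T_Wv=\dim W\cdot\operatorname{tr}v$.*
2. *In general, $d(T_Wv)=\dim W\cdot d(v)$.*

*Proof.* Let $H_b$ be the stable part of $(E_b\cap E_\varphi)\otimes\mathbb C$. By Lemma 4.1(4), $T_W$ maps $H_b$ to $H_{b'}$.

By Lemma 4.1(3), transfer equals $T_V/\dim V$ on $H_b$, for any nonzero $V$ of degree $b'-b$. So it maps $H_b$ to $H_{b'}$ and commutes with every $T_W$. Its adjoint $T_{V^*}/\dim V$ is the inverse transfer, so transfer is unitary.

The operators $U_W=\operatorname{tr}^{-1}\circ\,T_W$ therefore define an action on $H_b$ of the complexified representation ring $\mathcal O(S)^S$. The adjoint of $U_W$ is $U_{W^*}$, and $U_V=\dim V$ for $V\in\operatorname{Rep}\hat G$.

Suppose $s\in S$ has trace $\dim V$ on every $V\in\operatorname{Rep}\hat G$. Then $s$ is unipotent, so it has trace $\dim W$ on $W$. The map $S\to\operatorname{Spec}\mathcal O(S)^S$ is surjective. By the Nullstellensatz, a power of $W-\dim W$ lies in the ideal generated by the elements $V-\dim V$. Thus $U_W-\dim W$ is nilpotent. It commutes with its adjoint, so it is zero. This proves (1).

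For (2), take $V$ large for both $b$ and $b'$. Then $(T_Wv)^{\rm st}=T_W(v^{\rm st})$. By Lemma 4.1(2), both transfer and $v\mapsto v^{\rm st}$ preserve $d$. Hence
$$d(T_Wv)=d(T_Wv^{\rm st})=\dim W\cdot d(\operatorname{tr}v^{\rm st})=\dim W\cdot d(v).\qquad∎$$

Decomposing by characters of $Z_0$ preserves stability. So Theorem C follows from part (1), since $T_W$ preserves the lattice $E_\varphi$.

## 5. Proof of Theorem B

Let $\omega$ be the character by which $Z_0$ acts on $\pi$. We use the following observation twice.

$(*)$ *If $u\in E$ has norm one and $d(u)>0$, then $u$ is the character of a discrete series.*

Indeed, $\langle u,\Theta_\sigma\rangle$ is a nonzero integer for some discrete series $\sigma$. By Cauchy–Schwarz, $u=\pm\Theta_\sigma$, and $d(u)>0$ fixes the sign.

**Lemma 5.1.** *Under (a) or (b), there is an orthonormal set $\mathcal U\subset E_\varphi$ containing $\Theta_\pi$ such that every $T_V$ maps $\mathcal U$ into $\mathbb Z_{\ge0}\,\mathcal U$. In case (a), $d$ is constant on $\mathcal U$.*

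*Proof in case (a).* For a character $\chi$ of $S$, the operator $T_\chi$ is an isometry of $E_\varphi$ by Proposition 3.2. It preserves $d$ by Proposition 4.2. By $(*)$, $T_\chi\Theta_\pi$ is a discrete series character. Let $\mathcal U$ be the set of these. It has the required property because $V|_S$ is a sum of characters.

*Proof in case (b).* By [FS, §X.2], every $i_{b!}\sigma$ with parameter $\varphi$ has $b$ basic and $\sigma$ supercuspidal. We drop $i_{b!}$ from the notation.

First, $A=T_W\sigma$ is a finite direct sum of shifted irreducible representations. To see this, note that each $x_i$ acts as zero on $A$. So $A$ is a summand of its Koszul complex $A\otimes^{\mathbf L}_{\mathbb C[Z_0]}\omega$. That object is represented by a complex of supercuspidal representations on which $Z_0$ acts by $\omega$, and such representations form a semisimple category.

Next, suppose $\pi[j]$ is a summand of $T_W\pi$. We may take $W$ of degree $0$. Then $\pi[kj]$ is a summand of $T_{W^{\otimes k}}\pi$ for all $k\ge1$. The group $S$ has only finitely many irreducible representations of degree $0$, so the shifts that occur are bounded. Hence $j=0$.

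Now suppose $\sigma$ occurs in $T_W\pi$. By adjunction, some $\pi[j']$ is a summand of $T_{W^*}\sigma$. If $\sigma[j]$ is a summand of any $T_{W'}\pi$, then $\pi[j+j']$ is a summand of $T_{W^*\otimes W'}\pi$, so $j=-j'$. Thus the shift $j=j(\sigma)$ depends only on $\sigma$.

Let $\mathcal U$ consist of the $(-1)^{j(\sigma)}\Theta_\sigma$ for these $\sigma$. The object $T_V\sigma[j(\sigma)]$ is a summand of some $T_{V\otimes W}\pi$. It is therefore a sum of objects $\sigma'[j(\sigma')]$, as required. ∎

*Proof of Theorem B.* For $u,u'\in\mathcal U$, write $u\sim u'$ if $\langle T_Vu,u'\rangle>0$ for some $V$. This relation is reflexive, symmetric by adjointness, and transitive by nonnegativity. Let $\Pi$ be the class of $\Theta_\pi$, and put $\Pi_b=\Pi\cap E_b$.

The set $\Pi_b$ is finite by Lemma 4.1(1). For nonzero $V'$ of degree $b-b_0$, we have
$$T_{V'}\Theta_\pi\in\mathbb Z_{\ge0}\Pi_b,\qquad d(T_{V'}\Theta_\pi)>0.$$
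So $d$ is positive on at least one element of $\Pi_b$.

Choose $V$ large for $b$. By adding summands, arrange that the symmetric matrix $N$ of $T_V$ on the span of $\Pi_b$ has positive entries. By Lemma 4.1(2), the vector $(d(u))_{u\in\Pi_b}$ is an eigenvector of $N$ with eigenvalue $\dim V$. By Lemma 4.1(4), this eigenvalue is the spectral radius.

The Perron–Frobenius theorem now shows that this eigenvalue is simple and that all $d(u)$ have the same sign. That sign is positive. By $(*)$, $\Pi_b$ consists of discrete series characters, and we identify it with a set of discrete series.

Since $T_V\Theta_b=\dim V\cdot\Theta_b$, the function $\Theta_b$ is stable. If $v$ is any stable element, then $(\langle v,u\rangle)_{u\in\Pi_b}$ lies in the same eigenspace of $N$. This proves (2).

Let $V'$ have degree $b'-b$, and let $u'\in\Pi_{b'}$. Then
$$\langle T_{V'}\Theta_b,u'\rangle=\langle\Theta_b,T_{V'^*}u'\rangle=d(T_{V'^*}u')=\dim V'\cdot d(u').$$
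Hence $T_{V'}\Theta_b=\dim V'\cdot\Theta_{b'}$. Lemma 4.1(3) gives (1). Applying $d$ gives the first assertion of (3), and Lemma 5.1 gives the second. ∎

## 6. Fourier transforms and the Drinfeld tower

Now let $G=\mathrm{GL}_n$. Theorem A does not involve $\ell$, so we may choose
$$\ell\nmid p\cdot n!\prod_{j\le2n}(q^j-1).\tag{2}$$
The same condition then holds for all smaller $n$. In §§6.1–6.2, sheaves have coefficients in $\overline{\mathbb F}_\ell$. Stacks are v-stacks over $*=\operatorname{Spd}\overline{\mathbb F}_q$, and a subscript $C$ denotes base change to a complete algebraically closed perfectoid field.

### 6.1. The spaces

Let $D_m=\operatorname{End}\mathcal O(1/m)$. Let $\mathcal B_m=[*/D_m^\times]$ be the stack of bundles on the Fargues–Fontaine curve that are locally isomorphic to $\mathcal O(1/m)$, and let $\mathcal E$ be its universal bundle. The Banach–Colmez spaces
$$\mathbb V_m=H^0(\mathcal E),\qquad\mathbb V'_m=\operatorname{Ext}^1(\mathcal E,\mathcal O)$$
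are cohomologically smooth of dimension one over $\mathcal B_m$ [FS, §II.2]. Let $j:\mathcal X_m\to\mathbb V_m$ and $j':\mathcal X'_m\to\mathbb V'_m$ be the complements of the zero sections.

By the classification of bundles, a nonsplit extension of $\mathcal O(1/m)$ by $\mathcal O$ is $\mathcal O(1/(m+1))$. Conversely, a nonzero section of $\mathcal O(1/(m+1))$ has cokernel $\mathcal O(1/m)$. Thus
$$\mathcal X'_m=\mathcal X_{m+1}.$$
Also $\mathcal X_1=\mathrm{Div}^1$, whose sheaves are the smooth representations of $W_F$.

Let $Y_m$ and $Y'_m$ be the pullbacks of $\mathcal X_m$ and $\mathcal X'_m$ along $*\to\mathcal B_m$.

**Lemma 6.1.** *Let $Y$ be $Y_m$ or $Y'_m$, with $m\le n$.*

1. *$Y$ has one point, and its sheaves are the smooth representations of a profinite group. The space $Y_C$ is connected and not quasi-compact.*
2. *If $\mathcal G$ is an irreducible nonconstant sheaf on $Y$, then $R\Gamma_c(Y_C,\mathcal G)=0$.*

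*Proof.* The bundle $\mathcal O(\pm1/m)$ is the pushforward of $\mathcal O(\pm1)$ from the curve for the unramified extension $F_m/F$ of degree $m$. Hence $Y_m\cong\operatorname{Spa}K$, with $K=\overline{\mathbb F}_q((t^{1/p^\infty}))$ [FS, §II.2]. Likewise $Y'_m$ is the space $Y'_1$ for the field $F_m$.

Under $\mathcal X'_1=\mathcal X_2$, the map to $\mathcal B_1$ is the determinant. So $Y'_1$ is the quotient of $Y_2$ by the norm-one quaternions.

In both cases, therefore, $Y=(\operatorname{Spa}K)/H$, where $H$ is trivial or has pro-order $(q^m+1)p^\infty$. By (2), this order is prime to $\ell$. Sheaves on $Y$ are smooth representations of an extension $\Delta$ of $H$ by $I=\operatorname{Gal}(\bar K/K)$. The space $Y_C$ is the quotient of a punctured open disc by $H$. This proves (1).

The only possibly nonzero cohomology groups of $I$ are $H^0=\mathcal G^I$ and $H^1=\mathcal G_I(-1)$. The group $H$ acts trivially on the Tate twist, since it fixes $\overline{\mathbb F}_q$ and preserves the valuation. So the cohomology of $\Delta$ consists of $\mathcal G^\Delta$ and $\mathcal G_\Delta$. Both vanish in (2), and the same holds for $\mathcal G^\vee$.

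By [Sc, Thm. 19.5], $R\Gamma(Y_C,\mathcal G^\vee)=R\Gamma(Y,\mathcal G^\vee)=0$. Poincaré duality gives (2). ∎

### 6.2. The transform preserves irreducibility

Fix a nontrivial smooth character $\psi:F\to\overline{\mathbb F}_\ell^\times$. The lifts of a section to an extension form an $F$-torsor over $\mathbb V_m\times_{\mathcal B_m}\mathbb V'_m$. With $\psi$, this torsor defines a rank-one local system $\mathcal L$. Put
$$\mathbf F(A)=R\mathrm{pr}_!(\mathrm{pr}'^*A\otimes\mathcal L)[1],$$
a functor from complexes on $\mathbb V'_m$ to complexes on $\mathbb V_m$. Define $\mathbf F'$ in the other direction using $\mathcal L^{-1}$.

We use the following facts from [AL, §3].

- For a nonzero geometric point $v$ of either space, the local system $\mathcal L_v$ on the other space has $R\Gamma_c=0$.
- The functors $\mathbf F$ and $\mathbf F'$ are mutually inverse, up to twisting by a rank-one local system from $\mathcal B_m$.

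Directly from the definition, each functor sends a complex $\tau$ on the zero section to the pullback of $\tau[1]$.

Put $\Phi=j^*\mathbf Fj'_!$ and $\Phi'=j'^*\mathbf F'j_!$.

**Lemma 6.2.** *The functors $\Phi$ and $\Phi'$ take sheaves to sheaves in degree zero. They are exact and kill no nonzero sheaf.*

*Proof.* The two cases are symmetric, so consider $\Phi$. For the first claim, pull back along $*\to\mathcal B_m$. By Lemma 6.1(1) and passage to colimits, it suffices to treat a local system $\mathcal G$ of finite rank on $Y'_m$. The stalk of $\Phi\mathcal G$ at $v\in Y_m(C)$ is
$$R\Gamma_c(Y'_{m,C},\mathcal G\otimes\mathcal L_v)[1].$$
The group $H^0_c$ vanishes because the space is connected and not quasi-compact. By duality, $H^i_c=0$ for $i>2$, and $H^2_c$ is dual to $\operatorname{Hom}(\mathcal G_C,\mathcal L_v^{-1})$.

Suppose $H^2_c\ne0$ for one $v$. Then it is nonzero for all $v$, because $Y_m$ has only one point. For $v\ne w$, the local system $\mathcal L_{v-w}$ has $H^2_c=0$ and so is nontrivial. Hence the $\mathcal L_v$ are pairwise non-isomorphic on $Y'_{m,C}$. So $\mathcal G_C$ would have infinitely many non-isomorphic rank-one quotients, which is impossible in finite rank. This proves the first claim, and exactness follows.

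If $\Phi\mathcal G=0$, then $\mathbf Fj'_!\mathcal G$ is supported on the zero section. By inversion, $j'_!\mathcal G$ is pulled back from $\mathcal B_m$. It vanishes on the zero section, so it is zero. ∎

**Lemma 6.3.** *$\Phi$ takes irreducible sheaves on $\mathcal X_{m+1}$ to irreducible sheaves on $\mathcal X_m$.*

*Proof.* Let $\mathcal G$ be irreducible on $\mathcal X_{m+1}=[Y'_m/D_m^\times]$. On $Y'_m$, consider its maximal constant subsheaf and the sum of its nonconstant irreducible subsheaves. Both are $D_m^\times$-stable, and at least one is nonzero. So one of them is all of $\mathcal G$.

In the first case, $\mathcal G$ is the pullback of an irreducible representation $\tau$ of $D_m^\times$. Apply $j^*\mathbf F$ to the triangle
$$j'_!\mathcal G\to\tau_{\mathbb V'_m}\to0_*\tau.$$
The middle term is killed. So $\Phi\mathcal G$ is the pullback of $\tau$ to $\mathcal X_m$, which is irreducible by Lemma 6.1(1).

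In the second case, Lemma 6.1(2) shows that $\mathbf Fj'_!\mathcal G$ vanishes on the zero section. It therefore equals $j_!\Phi\mathcal G$. By inversion, $\Phi'\Phi\mathcal G$ is a rank-one twist of $\mathcal G$, hence irreducible. Since $\Phi'$ is exact and kills no nonzero sheaf, $\Phi\mathcal G$ is irreducible. ∎

### 6.3. Cohomology of the tower

Let $b$ be the class of $\mathcal O(1/n)$. Let $V$ be whichever of the standard representation and its dual has degree $-b$. For a representation $\rho$ of $D_n^\times$, put
$$K(\rho)=i_0^*T_Vi_{b!}\rho.$$
This is a complex of representations of $\mathrm{GL}_n(F)$ with an action of $W_F$. Its formation commutes with extension of the coefficient ring.

Concretely, let $\Omega$ classify fibrewise injections $\mathcal O^n\to\mathcal E$ with $\mathcal E\in\mathcal B_n$. Let $f:\Omega\to\mathrm{Div}^1$ record the support of the cokernel. The fibres of $f$ are Drinfeld's half-space. For torsion coefficients, $K(\rho)=Rf_!\rho[n-1]$ up to a Tate twist.

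**Proposition 6.4.** *Let $\rho$ be an irreducible $\overline{\mathbb Q}_\ell$-representation of $D_n^\times/\varpi^{\mathbb Z}$. The supercuspidal part of $\bigoplus_iH^i(K(\rho))$ is zero or irreducible as a representation of $\mathrm{GL}_n(F)\times W_F$.*

*Proof.* By (2), the group $D_n^\times/\varpi^{\mathbb Z}$ has pro-order prime to $\ell$. So $\rho$ has a $\overline{\mathbb Z}_\ell$-lattice $\rho^\circ$ with irreducible reduction $\bar\rho$. Pull $\bar\rho$ back to $\mathcal X_n$ and apply Lemma 6.3 repeatedly. The result $\Phi^{n-1}\bar\rho$ is an irreducible representation of $W_F$.

We identify this representation. By base change, it is the pushforward with compact supports to $\mathcal X_1$ of $\bar\rho[n-1]$, tensored with the $n-1$ Fourier kernels, from
$$\mathcal X_n\times_{\mathcal B_{n-1}}\mathcal X_{n-1}\times\cdots\times_{\mathcal B_1}\mathcal X_1.$$
This stack classifies a bundle $\mathcal E_n\in\mathcal B_n$ and nonzero sections $s_m$ of $\mathcal E_m$, where $\mathcal E_{m-1}=\mathcal E_m/\mathcal Os_m$. Equivalently, it classifies $\mathcal E_n$ together with a rank-$n$ subsheaf carrying a full flag with trivialized graded pieces.

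Extensions of $\mathcal O$ by $\mathcal O$ split locally. So the stack is $[\Omega/U]$, where $U\subset\mathrm{GL}_n(F)$ is the upper unitriangular group. The torsor of lifts of $s_m$ to $\mathcal E_{m+1}$ is induced by the superdiagonal entry $u_{n-m,n-m+1}$ of $U$. The product of the kernels is therefore a generic character of $U$. Up to a Tate twist, we obtain
$$\Phi^{n-1}\bar\rho\cong K(\bar\rho)_{U,\xi}$$
for a generic character $\xi$. Twisted $U$-coinvariants are exact. Hence
$$\bigoplus_iH^i(K(\bar\rho))_{U,\xi}\ \text{ is an irreducible representation of }W_F.\tag{3}$$

Now put $M=\bigoplus_iH^i(K(\rho^\circ))$. Hecke operators preserve admissibility over $\overline{\mathbb Z}_\ell$ [FS, Thm. IX.2.2], so $M^J$ is finitely generated for each open pro-$p$ subgroup $J$. As $\overline{\mathbb Z}_\ell$ is a valuation ring, $M\otimes\overline{\mathbb F}_\ell$ embeds in $\bigoplus_iH^i(K(\bar\rho))$.

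Let $N$ be the supercuspidal summand of $M[1/\ell]$, and let $N^\circ$ be the image of $M$ in $N$. Each $(N^\circ)^J$ is finite free. The reduction $\bar N=N^\circ\otimes\overline{\mathbb F}_\ell$ is a subquotient of $\bigoplus_iH^i(K(\bar\rho))$.

The representation $\bar N$ is cuspidal. Indeed, for each proper parabolic, every vector of $N^\circ$ is killed by averaging over some pro-$p$ subgroup of the unipotent radical. This persists after reduction.

Suppose $N_1$ is a nonzero proper $\mathrm{GL}_n(F)\times W_F$-subrepresentation of $N$. Then $(N_1\cap N^\circ)^J$ is a direct summand of $(N^\circ)^J$ for every $J$. So $\bar N$ also has a nonzero proper subrepresentation. Every nonzero cuspidal $\overline{\mathbb F}_\ell$-representation of $\mathrm{GL}_n(F)$ has nonzero $(U,\xi)$-coinvariants [Vi, Ch. III]. Thus $\bar N_{U,\xi}$ has length at least two over $W_F$, contradicting (3). ∎

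## 7. Proof of Theorem A

On inner forms of $\mathrm{GL}_n$, stable conjugacy is conjugacy, so every element of $E$ is stable. Transfer is therefore an isometry $E_b\otimes\mathbb C\to E_{b'}\otimes\mathbb C$. Theorem B(2) forces every packet to be a singleton. So Theorem B gives:

$(**)$ *If $\pi$ is a discrete series of $\mathrm{GL}_n(F)$ and $S_{\varphi_\pi}$ is abelian, then the transfer of $\Theta_\pi$ to any $G_b$ is a discrete series character.*

**Proposition 7.1.** *Under (2), every supercuspidal representation of $\mathrm{GL}_n(F)$ has irreducible parameter, and $S_{\varphi_\pi}$ is a torus for every discrete series $\pi$.*

This is known by global methods [FS, §IX.7]. We need a local proof.

*Proof.* Use induction on $n$; the case $n=1$ is clear.

Let $\pi_1$ be a non-supercuspidal discrete series. By [Ze], its cuspidal support is $\tau,\tau|\cdot|,\dots,\tau|\cdot|^{k-1}$, where $k>1$ and $\tau$ is a supercuspidal representation of $\mathrm{GL}_{n/k}(F)$. So
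$$\varphi_{\pi_1}=\bigoplus_{i=0}^{k-1}\varphi_\tau|\cdot|^i.$$
The summands are irreducible by induction, and they have distinct determinants. Hence $S_{\varphi_{\pi_1}}=\mathbb G_m^k$. By $(**)$, $\Theta_{\pi_1}$ transfers to an irreducible character $\Theta_{\rho_1}$ of $D_n^\times$.

Now let $\pi$ be supercuspidal. After twisting, $\varpi$ acts trivially; take $\omega=1$. The transfer of $\Theta_\pi$ to $D_n^\times$ is nonzero. So there is an irreducible $\rho$ with $\langle\Theta_\pi,\operatorname{tr}\Theta_\rho\rangle\ne0$. In particular $\varphi_\rho=\varphi_\pi$.

Since transfer is an isometry, $\rho$ differs from every $\rho_1$ above. Therefore $\operatorname{tr}\Theta_\rho$ is orthogonal to all non-supercuspidal discrete series. By (H1), it is a combination of supercuspidal characters.

By (G4), the elliptic character of $K(\rho)$ is $n\operatorname{tr}\Theta_\rho$. The coefficient of a supercuspidal character in it is the alternating multiplicity of that representation in the cohomology. Proposition 6.4 now shows that the supercuspidal cohomology is $\pi\boxtimes\kappa$, in a single degree, for an irreducible representation $\kappa$ of $W_F$. Hence
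$$n\operatorname{tr}\Theta_\rho=\pm\dim\kappa\cdot\Theta_\pi.$$
Taking norms gives $\dim\kappa=n$.

It remains to compare $\kappa$ with $V\circ\varphi_\pi$. Apply the Cayley–Hamilton theorem to the tautological vector bundle attached to $V$, and use (G2). This shows that each $a\in\mathbb C[W_F]$, acting on $K(\rho)$, satisfies its characteristic polynomial on $V\circ\varphi_\pi$.

If $\kappa$ were not a constituent of $V\circ\varphi_\pi$, the Jacobson density theorem would give an $a$ acting as $0$ on $V\circ\varphi_\pi$ and as $1$ on $\kappa$. Then $a^n$ would kill $\kappa$, a contradiction. Both representations have dimension $n$, so $V\circ\varphi_\pi\cong\kappa$. Thus $\varphi_\pi$ is irreducible and $S_{\varphi_\pi}=\mathbb G_m$. ∎

Every inner form of $\mathrm{GL}_n$ is some $G_b$. By Proposition 7.1 and $(**)$, each discrete series $\pi$ of $\mathrm{GL}_n(F)$ has a discrete series $\pi'$ of $G_b(F)$ with $\Theta_{\pi'}=\operatorname{tr}\Theta_\pi$. This is the identity in Theorem A. By orthonormality, $\pi'$ is unique and $\pi\mapsto\pi'$ is injective.

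Finally, let $\sigma$ be a discrete series of $G_b(F)$. The transfer of $\Theta_\sigma$ to $\mathrm{GL}_n(F)$ is nonzero, so by (H1) it pairs nontrivially with some discrete series $\pi$. Then $\langle\Theta_\sigma,\Theta_{\pi'}\rangle\ne0$, so $\sigma=\pi'$. The map is therefore bijective. Mieda's map is characterized by the same character identity [Mi], so it is the inverse of this bijection. ∎
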